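# Short Cycles and the Randomized Communication Complexity of $s$–$t$ Connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two players each hold some edges of an $n$-vertex graph and wish to know whether two given vertices lie in the same component. Hajnal, Maass and Turán showed in 1988 that deterministic protocols need $\Theta(n\log n)$ bits. We prove the same for randomized protocols with constant error, improving the linear lower bound. It follows that bipartite perfect matching needs $\Omega(n\log n)$ bits, and that the randomized cut query complexity of $s$–$t$ connectivity is $\Theta(n)$.

The proof has three parts. The first replaces a large rectangle in $\mathfrak S_n\times\mathfrak S_n$ by a pair of random permutations whose local statistics are those of a Markov chain. The second shows that a bottleneck in this chain forces a surplus of short cycles, which cannot be typical of a partition into rectangles. The third concludes that a short protocol cannot predict where long paths end, and embeds set disjointness in the endpoints.

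## 1. Introduction

### 1.1. Overview

Verifying an answer can be easier than finding it. Many lower bounds in communication complexity really concern verification, since they show that no large rectangle of inputs supports a single answer. When both answers have short certificates, one must instead use the fact that the rectangles of a protocol do not overlap. We do this for one of the oldest graph problems in the subject.

**Definition 1.1.** In the problem $\mathrm{STCONN}_n$, Alice and Bob each receive a set of edges on the same $n$ vertices, two of which are called $s$ and $t$. They must decide whether the union of their edges joins $s$ to $t$. We write $\mathrm R(f)$ for the least number of bits used by a public-coin protocol that computes $f$ with error at most $1/3$ on every input. The number of rounds is unrestricted.

The communication complexity of undirected reachability was studied by Babai, Frankl and Simon [BFS]. Alice can send a spanning forest, so $O(n\log n)$ bits suffice. Hajnal, Maass and Turán [HMT] proved this optimal for deterministic protocols. For constant error, the best lower bound we know of in the literature is $\Omega(n)$, which comes from set disjointness [KS, Ra]. We close the gap.

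**Theorem 1.2.** $\mathrm R(\mathrm{STCONN}_n)=\Theta(n\log n)$.

**Corollary 1.3.** The following hold for randomized algorithms with error $1/3$.

1. Deciding whether a bipartite graph on $n$ vertices has a perfect matching requires $\Omega(n\log n)$ bits of communication.
2. If Alice holds $\sigma\in\mathfrak S_n$ and Bob holds $\tau\in\mathfrak S_n$, then deciding whether $1$ and $2$ lie in the same cycle of $\tau\sigma^{-1}$ takes $\Theta(n\log n)$ bits.
3. Deciding $s$–$t$ connectivity of a simple $n$-vertex graph takes $\Theta(n)$ cut queries.

The first bound is within a factor $O(\log n)$ of the protocol of Blikstad et al. [BBEMN]. The upper bound in the third item is due to Apers et al. [AEG].

The closest earlier work concerns connectivity of the whole graph. Raz and Spieker [RS] proved that its nondeterministic complexity is $\Omega(n\log\log n)$. Zhang [Zh] recently settled that complexity, and also proved a randomized lower bound $\Omega(n\log\min(1/\xi,n))$ for error probability $\xi$.

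No superlinear nondeterministic bound holds for our problem. A cut certifies that $s$ and $t$ are disconnected. To certify that they are connected, it suffices to name a vertex set $W$ such that Alice has a subgraph whose odd-degree vertices form $W$, and Bob has one whose odd-degree vertices form $W\triangle\{s,t\}$. Thus $2^{O(n)}$ monochromatic rectangles cover all inputs, and bounding the size of nearly monochromatic rectangles cannot prove Theorem 1.2.

Our language of local functions comes from the work of Hamaker and Rhoades [HR]. They call a function on $\mathfrak S_n$ *local* if it is a linear combination of indicators of small partial permutations. They show that the mean of a local function on a conjugacy class is governed by the numbers of short cycles, and they compute with a partial permutation by gluing its paths into cycles. We prove a loosely analogous statement for rectangles: what a large rectangle reveals about our local statistic is bounded by its surplus of short cycles. We use their notation and path gluing but none of their theorems.

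**Example 1.4.** Let $m_\ell$ count the $\ell$-cycles of $\pi=\tau\sigma^{-1}$. For uniform $\sigma$ and $\tau$ we have $\mathbb E\,m_\ell=1/\ell$.

Fix a set $U$ of size $n/2$, and consider the rectangle on which $\sigma$ and $\tau$ both preserve $U$. There $\mathbb E\,m_\ell=2/\ell$ for $\ell\le n/2$. Knowing a cut doubles the number of short cycles.

Next divide $[n]$ into $p$ equal layers. Consider the rectangle on which $\sigma$ preserves each layer and $\tau$ shifts the layers cyclically. There $\mathbb E\,m_\ell$ is $p/\ell$ if $p\mid\ell$, and $0$ otherwise. Short cycles are redistributed, but on average over lengths much larger than $p$ none are lost.

### 1.2. Rectangles and Short Cycles

Example 1.4 is representative. We define a local class function $X$, a weighted count of short cycles, whose mean on $\mathfrak S_n$ is at most $1$. No large rectangle can push the mean of $X$ much below $1$, and an approximate cut pushes it up to nearly $2$. The cells of a partition must average to the true mean, so few of them can know a cut.

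To prove this we pass from a rectangle to a *tame pair* of random permutations. Fixing the coordinates that are not spread out is familiar from lifting theorems [GLMWZ] and from extremal problems on permutations [KLR, KZ]. The stability under conditioning that we also need is related to correlation rounding [RT] and to Austin's decomposition into concentrated measures [Au]. We obtain both properties from one maximization. Giving a test function negative weight, so that it cancels when summed over a partition, is the principle behind the smooth rectangle bound [JK] and the Gap-Hamming lower bound [CR].

### 1.3. Prediction and Disjointness

Mark a sparse set of vertices and color the marks $0$ or $1$. The color of the next mark along a cycle is almost invariant under $\pi$, so a protocol that predicts it knows an approximate cut. This leads to the following statement, which is contained in Theorem 5.3.

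**Theorem 1.5.** There is $\varepsilon>0$ such that the following holds for large $n$. Let $D\subseteq[n]$ have size between $n^{0.979}$ and $n^{0.981}$, and let $y:D\to\{0,1\}$ have mean $\bar y$. Choose $\sigma,\tau\in\mathfrak S_n$ and $i\in D$ uniformly and independently. Let $z$ be the color of the next mark after $i$ on its cycle in $\tau\sigma^{-1}$. If $\Pi$ is the cell containing $(\sigma,\tau)$ in a partition into at most $n^{\varepsilon n/2}$ rectangles, then
$$\mathbb E\,\bigl|\mathbb P(z=1\mid \Pi,i)-\bar y\bigr|\le 0.014 .$$

The full theorem allows extra side information, given which $z$ depends on only one player's input. We can then run the argument of [Ra, BJKS] for set disjointness on two families of such bits. The resulting graph, with two systems of paths meeting in the middle, resembles those of Guruswami and Onak [GO]. Here, however, the position of a vertex along its path is hidden.

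### Outline

**Section 2** fixes notation. **Section 3** constructs tame pairs and their Markov models. **Section 4** counts short cycles. **Section 5** proves the prediction theorem, and **Section 6** deduces Theorem 1.2 and Corollary 1.3. **Section 7** lists some open problems.

## 2. Background

### 2.1. Partial permutations

A *partial permutation* of size $k$ is a pair $(I,J)$ of lists, each consisting of $k$ distinct elements of $[n]$. The function $\mathbf 1_{IJ}$ indicates the permutations sending $I$ to $J$. The directed graph of $(I,J)$ consists of some cycles and exactly $n-k$ paths, where an isolated vertex counts as a path. To complete $(I,J)$ to a permutation, one joins the last vertex of each path to the first vertex of some path. This is the gluing behind the path power sums of [HR].

We regard $(\sigma,\tau)\in\mathfrak S_n\times\mathfrak S_n$ as a list of $n$ *arcs*, where arc $b$ runs from $\sigma(b)$ to $\tau(b)$. These arcs form the permutation $\pi=\tau\sigma^{-1}$. Local functions of $\pi$ split between the players, because
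$$\mathbf 1_{IJ}(\tau\sigma^{-1})=\sum_E\mathbf 1_{EI}(\sigma)\,\mathbf 1_{EJ}(\tau),$$
where $E$ ranges over lists of $k$ distinct arcs.

We name the terms of such expansions by walks. A *walk* of length $\ell$ is a sequence $(u_0,b_1,u_1,\dots,b_\ell,u_\ell)$ of vertices and arcs. It *occurs* if $\sigma(b_i)=u_{i-1}$ and $\tau(b_i)=u_i$ for all $i$.

### 2.2. Protocols

A *rectangle* is a product set $A\times B$. The transcripts of a deterministic $c$-bit protocol partition the inputs into at most $2^c$ rectangles. We assume that the transcript determines the output. Independent inputs remain independent after conditioning on a rectangle.

For any input distribution, the coins of a randomized protocol can be fixed without increasing its average error. A constant number of repetitions lowers the error from $1/3$ to $1/100$.

### 2.3. Parameters

Throughout, $n$ is sufficiently large and
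$$\alpha=\delta=10^{-3},\qquad \varepsilon=\alpha\delta^3/10,\qquad r=n^\alpha,\qquad L=r^2,\qquad K=\lceil r^{22}\rceil .$$
We have not optimized these values. Every $o(1)$ term is uniform in all data other than $n$.

## 3. Tame Pairs

In this section we replace rectangles by random pairs that behave locally like Markov chains.

### 3.1. From rectangles to tame pairs

Let $\sigma,\tau$ be independent random permutations, and put
$$P(b,v)=\mathbb P(\sigma(b)=v),\qquad Q(b,v)=\mathbb P(\tau(b)=v).$$
Both matrices are doubly stochastic. We write $P_{\mathcal E}$ for the matrix $P$ computed conditionally on an event $\mathcal E$.

**Definition 3.1.** The pair $(\sigma,\tau)$ is *tame* if there is a set $S\subseteq[n]$ with $|S|\le\delta^3n$ such that:

- **(T1)** $\sigma(b)$ and $\tau(b)$ are deterministic for $b\in S$.
- **(T2)** $P(b,v)\le r/n$ and $Q(b,v)\le r/n$ for all $b\notin S$ and all $v$.
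- **(T3)** If $\mathcal E$ is determined by $\sigma$ and $\mathbb P(\mathcal E)\ge\exp(-n^{1/4})$, then $\sum_{b,v}|P_{\mathcal E}(b,v)-P(b,v)|\le n^{2/3}$. The same holds for $\tau$ and $Q$.

**Proposition 3.2.** Let $g:\mathfrak S_n\times\mathfrak S_n\to(-\infty,3]$. If $\sum_{A\times B}g\ge n^{-\varepsilon n}\,n!^2$ for some rectangle $A\times B$, then $\mathbb E\,g(\sigma,\tau)>0$ for some tame pair.

*Proof.* For a row-stochastic matrix $M$, put $w_M(\sigma)=\prod_bM(b,\sigma(b))^\varepsilon\le1$. For nonnegative functions $f,f'$ on $\mathfrak S_n$, write
$$\|f\|=\sum_\sigma f(\sigma),\qquad \langle f,f'\rangle=\sum_{\sigma,\tau}f(\sigma)g(\sigma,\tau)f'(\tau).$$

A *configuration* consists of a set $S\subseteq[n]$, row-stochastic matrices $M,M'$, and functions $0\le f\le w_M$ and $0\le f'\le w_{M'}$. We require that all permutations in the support of $f$ agree on $S$, and likewise for $f'$. Its *value* is
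$$\omega^{|S|}\,\frac{\langle f,f'\rangle}{\sqrt{\|f\|\,\|f'\|}},\qquad\text{where }\omega=n^{1-\alpha/4},$$
or $0$ if $f$ or $f'$ vanishes. The value is continuous on a compact set, so we may fix a configuration that maximizes it.

**Step 1: the size of $S$.** Take $S=\varnothing$, both matrices constant, and the functions $n^{-\varepsilon n}\mathbf 1_A$ and $n^{-\varepsilon n}\mathbf 1_B$. This configuration has value at least $n^{-2\varepsilon n}n!$. Hence the maximizer has $\gamma:=\langle f,f'\rangle>0$. Let $\sigma,\tau$ be independent with laws $f/\|f\|$ and $f'/\|f'\|$. Then $\mathbb E\,g>0$ and (T1) holds.

With $k=|S|$ we have $\|f\|,\|f'\|\le(n-k)!\le(e/n)^kn!$, so the value is at most $3(e\omega/n)^kn!$. Therefore $(n^{\alpha/4}/e)^k\le3n^{2\varepsilon n}$. Since $2\varepsilon=\alpha\delta^3/5$, this gives $k\le\delta^3n$.

**Step 2: a first-order condition.** Decreasing $f$ at a point $\sigma_0$ of its support cannot increase the value. Differentiating gives $\sum_\tau g(\sigma_0,\tau)f'(\tau)\ge\gamma/(2\|f\|)$. Thus every $\tilde f\ge0$ supported within the support of $f$ satisfies
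$$\langle\tilde f,f'\rangle\ge\frac{\gamma\,\|\tilde f\|}{2\|f\|}.\tag{3.1}$$

**Step 3: property (T2).** Fix $b\notin S$ and $v$, and put $p=P(b,v)$. Let $\tilde f$ be the restriction of $f$ to $\{\sigma(b)=v\}$, and let $f'_x$ be the restriction of $f'$ to $\{\tau(b)=x\}$. The functions $\tilde f,f'_x$ form a configuration with the set $S\cup\{b\}$. By maximality,
$$\langle\tilde f,f'_x\rangle\le\frac\gamma\omega\sqrt{p\,\|f'_x\|/\|f'\|}.$$
Sum over $x$, and use (3.1) on the left and Cauchy–Schwarz on the right. We get $p/2\le\sqrt{pn}/\omega$, so $p\le4n/\omega^2\le r/n$.

**Step 4: property (T3).** For any row-stochastic $\tilde M$, put $\tilde f=fw_{\tilde M}/w_M$ on the support of $f$, and $\tilde f=0$ elsewhere. Replacing $(M,f)$ by $(\tilde M,\tilde f)$ gives a configuration. By (3.1), its value is at least $\frac12\sqrt{\|\tilde f\|/\|f\|}$ times the maximum. Hence $\|\tilde f\|\le4\|f\|$, that is,
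$$\mathbb E\bigl[w_{\tilde M}(\sigma)/w_M(\sigma)\bigr]\le4 .$$
Take $\tilde M=P_{\mathcal E}$, restrict the expectation to $\mathcal E$, and apply Jensen's inequality. This gives
$$\varepsilon\sum_b\mathrm{KL}\bigl(P_{\mathcal E}(b,\cdot)\,\|\,M(b,\cdot)\bigr)\le\log\frac4{\mathbb P(\mathcal E)}.$$
If $\mathbb P(\mathcal E)\ge\exp(-n^{1/4})$, then Pinsker's inequality and Cauchy–Schwarz give $\sum_{b,v}|P_{\mathcal E}-M|=O(n^{5/8})$. The same bound holds for the sure event, and (T3) follows from the triangle inequality.

Steps 2–4 apply to $\tau$ by symmetry. ∎

### 3.2. The Markov model

Fix a tame pair. Call the arcs in $S$ *fixed* and the others *free*. The fixed arcs form a partial permutation. Let $V=[n]\setminus\sigma(S)$ be the set of last vertices of its paths. For $u\in V$, let $u^-$ be the first vertex of the path ending at $u$, and let $h(u)$ be its number of vertices. Then
$$\sum_{u\in V}(h(u)-1)\le|S|\le\delta^3n.\tag{3.2}$$

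The *model* is the Markov chain that moves from a vertex $u$ to an arc $b$ with probability $P(b,u)$, and from there to a vertex $v$ with probability $Q(b,v)$. Its transition matrix $G=P^{\mathsf T}Q$ is doubly stochastic. It follows fixed arcs deterministically, takes a free arc exactly when it is in $V$, and then lands at the first vertex of a fixed path. The *weight* of a walk is $\prod_iP(b_i,u_{i-1})Q(b_i,u_i)$.

Given a tuple of walks, list in order the pairs $(b_i,u_{i-1})$ for which $b_i$ is free. This is its *$\sigma$-list*. The pairs $(b_i,u_i)$ with $b_i$ free form its *$\tau$-list*. We say that $\sigma$ contains $(b,u)$ if $\sigma(b)=u$.

A $\sigma$-list $e_1,e_2,\dots$ is *good* if for every $k$
$$P(e_k)\ge n^{-3}\quad\text{and}\quad\mathbb P(\sigma\text{ contains }e_k\mid\sigma\text{ contains }e_1,\dots,e_{k-1})\ge(1-r^{-50})P(e_k).$$
Good $\tau$-lists are defined in the same way using $Q$. A tuple is *good* if both of its lists are good. By independence of $\sigma$ and $\tau$, a good tuple of total length at most $r^{25}$ satisfies
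$$\mathbb P(\text{all its walks occur})\ge(1-r^{-24})\cdot(\text{the product of their weights}).\tag{3.3}$$

**Lemma 3.3.** Run at most $2r^2$ independent walks of the model, each of length $2K$. Suppose that each starting distribution gives every vertex probability at most $r^{21}/n$. Then the resulting tuple is good with probability at least $1-r^{-200}$.

*Proof.* Generate the walks one after another. Each list has at most $r^{25}$ entries.

Stop just after the arc of the $(k-1)$st entry of the $\sigma$-list is chosen, and suppose this list is good so far. The event that $\sigma$ contains these entries has probability at least $(n^{-3}/2)^{r^{25}}\ge\exp(-n^{1/4})$. By (T3), the pairs $e$ that would violate goodness as the next entry satisfy
$$\sum_eP(e)\le r^{50}n^{2/3}+n^{-1}\le2r^{50}n^{2/3}.$$

The next entry can have a given vertex $u\in V$ in only two ways. The current walk may land at $u^-$, which has probability at most $r/n$ by (T2). Alternatively, a later walk may start at one of the last $2K$ vertices of the fixed path ending at $u$. The total probability is at most
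$$r/n+2r^2\cdot2K\cdot r^{21}/n\le r^{46}/n .$$
The arc is then drawn from $P(\cdot,u)$. So the $k$th entry is the first violation with probability at most $2r^{96}n^{-1/3}$.

For the $\tau$-list, stop just before a free arc is chosen. Each arc then has probability at most $r/n$, and the next vertex is drawn from $Q$. The same estimate follows. Summing over $k$ and over both lists gives at most $4r^{121}n^{-1/3}\le r^{-200}$. ∎

Combining the lemma with (3.3) yields the following.

**Corollary 3.4.** Under the hypotheses of Lemma 3.3, replace the model walks by the walks that occur in $(\sigma,\tau)$ from the same independent starting points. The law of the tuple changes by $o(1)$ in total variation.

## 4. Short Cycles

Our test function is the $K$-local class function
$$X(\pi)=\sum_{\ell\le K}\frac\ell L\,e^{-\ell/L}\,m_\ell(\pi).$$
For uniform $\pi$ we have
$$\mathbb E\,X=\frac1L\sum_{\ell\le K}e^{-\ell/L}\le1.\tag{4.1}$$
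In this section we bound $\mathbb E\,X$ from below for a tame pair.

### 4.1. Gluing paths

Contracting the fixed paths turns the model into a chain on $V$. Define
$$H(u,u')=\sum_{b\notin S}P(b,u)\,Q(b,u'^{\,-}),\qquad T(u,u')=H(u,u')\,e^{-h(u')/L}.$$
The matrix $H$ is doubly stochastic. By (T2), every entry of $H$ is at most $r/n$, and so is every entry of $H^k$ for $k\ge1$. In particular, $\operatorname{tr}H^k\le r$.

**Lemma 4.1.** For a tame pair, $\displaystyle\mathbb E\,X\ge\frac1L\sum_{k\ge1}\operatorname{tr}T^k-o(1)$.

*Proof.* A *circuit of order $k$* is a sequence $(u_1,b_1,\dots,u_k,b_k)$ with all $u_i\in V$ and all $b_i$ free. Put $u_{k+1}=u_1$. Inserting the fixed paths gives a closed walk from $u_1$ of length $\ell=\sum_ih(u_i)\ge k$ and weight $\prod_iP(b_i,u_i)Q(b_i,u_{i+1}^-)$. Thus
$$\frac1L\sum_k\operatorname{tr}T^k=\frac1L\sum_{\text{circuits}}e^{-\ell/L}\cdot\text{weight}.\tag{4.2}$$
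We discard three kinds of circuits, using $\frac1L\sum_{k\ge1}e^{-k/L}\le1$.

**Long circuits.** Those with $\ell>K$ contribute at most
$$\frac1Le^{-K/(2L)}\sum_kre^{-k/(2L)}=o(1).$$

**Circuits that repeat some $u_i$.** For $0<a<k$ we have $\sum_uH^a(u,u)H^{k-a}(u,u)\le r^2/n$. So for each order $k\le K$ these circuits have total weight at most $K^2r^2/n=o(1)$.

**Circuits with $\ell\le K$ that are not good.** Fix the order $k$. Suppose first that the $\sigma$-list is not good. Bound the factor $Q(b_k,u_1^-)$ by $r/n$. What remains is the probability that the model, started at $u_1$, follows the circuit as far as the arc $b_k$. These initial segments are mutually exclusive, and each contains the whole $\sigma$-list. Summing over $u_1$ and applying Lemma 3.3 to one walk with uniform start bounds the total weight by $r\cdot r^{-200}$.

If the $\tau$-list is not good, bound $P(b_1,u_1)$ by $r/n$ instead, and sum over $b_1$. The same bound follows, because a model walk with uniform start has a uniform first arc.

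The remaining circuits contribute at most $r$ to (4.2). By (3.3), replacing their weights by their probabilities of occurring loses at most $r^{-23}$.

Each remaining circuit that occurs traces an $\ell$-cycle of $\pi$. That cycle has $k$ vertices in $V$, so it is traced by at most $k\le\ell$ of these circuits. Together they contribute at most $(\ell/L)e^{-\ell/L}$, which is the contribution of the cycle to $X$. ∎

### 4.2. Almost closed sets

For $U\subseteq V$, let $T_U$ and $H_U$ be the corresponding principal submatrices, and put
$$\partial U=\sum_{u\in U,\ u'\in V\setminus U}H(u,u').$$
Double stochasticity gives $\partial U=\partial(V\setminus U)$. The next lemma says that every almost closed set produces its own full share of short cycles.

**Lemma 4.2.** If $|U|\ge\delta^2n$ and $\partial U\le nr^{-8}$, then
$$\frac1L\sum_{k\ge1}\operatorname{tr}T_U^k\ge1-\frac{\delta^3n}{|U|}-o(1).$$

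*Proof.* **Step 1: a circulation inside $U$.** Among matrices $0\le Y\le H_U$ whose row sum at each vertex equals the column sum there, choose one of largest total mass $|Y|$. The support of $H_U-Y$ has no directed cycle. Order $U$ so that all edges of this support point forward.

The mass of $H_U-Y$ leaving an initial segment equals the net outflow of $H_U$ from that segment, which is at most $\partial U$. Cut $U$ into at most $\lceil r^4\rceil$ intervals, each of size at most $2nr^{-4}$. The mass of $H_U-Y$ between different intervals is at most $2nr^{-4}$. The mass within intervals is at most $n\cdot2nr^{-4}\cdot r/n$. Since $H_U$ has total mass $|U|-\partial U$, we obtain
$$|Y|\ge|U|-3nr^{-3}.$$

**Step 2: the spectral radius.** Let $x(u)\le1$ be the row sums of $Y$. The chain with transitions $Y(u,u')/x(u)$ has stationary law $x/|Y|$. Running it from this law, we find that the sum of the entries of $T_U^k$ is at least
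$$\mathbb E\prod_{i=1}^kx(u_{i-1})\,e^{-h(u_i)/L}\ \ge\ \exp\Bigl(-\frac k{|Y|}\sum_{u\in U}x(u)\Bigl(\log\frac1{x(u)}+\frac{h(u)}L\Bigr)\Bigr),$$
by Jensen's inequality. Put $h(U)=\sum_{u\in U}h(u)$, and recall that $x\log(1/x)\le1-x$. The spectral radius $\mu$ of $T_U$ therefore satisfies
$$\mu\ge\exp\Bigl(-\frac{3nr^{-3}+h(U)/L}{|Y|}\Bigr)=\exp\Bigl(-(1+o(1))\frac{h(U)}{L|U|}\Bigr).$$
By Perron–Frobenius, $\mu$ is an eigenvalue. Also $\mu\le e^{-1/L}<1$.

**Step 3: the other eigenvalues.** For $|\zeta|<1$ we have
$$\operatorname{Re}\frac{\zeta^2}{1-\zeta}\ge-6|\zeta|^2.$$
This is immediate for $|\zeta|\le\frac12$. Otherwise it follows from $\frac{\zeta^2}{1-\zeta}=\frac1{1-\zeta}-1-\zeta$ and $\operatorname{Re}\frac1{1-\zeta}\ge\frac12$.

By Schur's inequality, the eigenvalues $\mu_i$ of $T_U$ satisfy $\sum_i|\mu_i|^2\le\sum_{u,u'}T_U(u,u')^2\le r$. Hence
$$\sum_{k\ge2}\operatorname{tr}T_U^k=\sum_i\frac{\mu_i^2}{1-\mu_i}\ge\frac{\mu^2}{1-\mu}-6r\ge(1-o(1))\frac{L|U|}{h(U)}-6r .$$
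Divide by $L=r^2$, and use $h(U)\le|U|+\delta^3n$ from (3.2). ∎

All entries of $T$ are nonnegative, so $\operatorname{tr}T^k\ge\operatorname{tr}T_U^k+\operatorname{tr}T_{V\setminus U}^k$. Applying Lemma 4.2 first to $V$, and then to both sides of a cut, proves the result of this section.

**Proposition 4.3.** Every tame pair satisfies $\mathbb E\,X\ge1-2\delta^3-o(1)$. If some $U\subseteq V$ has $|U|,|V\setminus U|\ge\delta^2n$ and $\partial U\le nr^{-8}$, then $\mathbb E\,X\ge2-2\delta-o(1)$.

## 5. Local Predictions

Throughout this section, $D\subseteq[n]$ is a set of $d$ *marks* with $r^{19}\le n/d\le r^{21}$. We fix a coloring $y:D\to\{0,1\}$ with mean $\bar y$.

### 5.1. Probes

The *route* of a vertex $v$ is the walk from $v$ up to its first visit to $D$. It has length $0$ if $v\in D$, and it is infinite if it never visits $D$. Its *color* is the value of $y$ at its endpoint, or $0$ if it is infinite. The *excursion* of a mark $i$ is the walk $(u_0,b_1,u_1,\dots,u_\lambda)$ from $u_0=i$ up to its first visit to $D$ at a time $\lambda\ge1$.

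Put $\Delta=\lceil\delta n/d\rceil$ and $q=\lceil r^2\rceil$. A *probe* chooses a mark $i$, a depth $j\in[\Delta]$, and $q-1$ *decoy* vertices in $[n]$, all uniformly and independently. Its *outcome* is the color $z=y(u_\lambda)$ at the end of the excursion of $i$. Its *record* $\Gamma$ is defined as follows.

- If $\lambda<j$, the probe *fails*, and $\Gamma$ consists of $j$ and the whole excursion.
- Otherwise, insert $u_j$ at a uniformly random position among the decoys, giving a list $v_1,\dots,v_q$. Then $\Gamma$ consists of the initial segment $(u_0,b_1,\dots,u_{j-1},b_j)$, the list, and the routes of all listed vertices.

The record does not say which listed vertex is $\tau(b_j)$. We call it *short* if all its routes have length at most $K$.

**Observation 5.1.** If $\sigma$ and $\tau$ are independent, then they remain independent given $\Gamma$. Moreover, $z$ is determined by $\Gamma$ and $\tau$.

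Indeed, the likelihood of a record is a constant times two indicators, saying that $\sigma$ and $\tau$ take the recorded values. If the probe does not fail, there is a further factor $|\{k:v_k=\tau(b_j)\}|$, and $z$ is the recorded color of the route of $\tau(b_j)$.

For uniform $\pi$, revealing the excursion one step at a time gives
$$\mathbb P(\lambda>k)=\binom{n-k}{d}\Big/\binom nd\le(1-d/n)^k,\qquad\mathbb P(\lambda=k)\le d/n.\tag{5.1}$$
Similarly, the route of a decoy is longer than $K$ with probability at most $K/n+(1-d/n)^K$. Hence, for uniform $\sigma$ and $\tau$,
$$\mathbb P(\text{failure})\le\delta,\qquad\mathbb P(\Gamma\text{ is not short})=o(1).\tag{5.2}$$

### 5.2. Probing a tame pair

The next proposition bounds the advantage of any predictor by the surplus of short cycles.

**Proposition 5.2.** Let $\psi$ be a function of records that takes values in $[-1,1]$ and vanishes on records that are not short. Put
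$$F=\psi(\Gamma)(z-\bar y)-2\cdot\mathbf 1_{\mathrm{failure}} .$$
Then every tame pair satisfies $\mathbb E\,F<2(\mathbb E\,X-1)+11\delta$.

*Proof.* Let $\varphi(v)$ be the probability that the route of $v$ in the model has color $1$. Let $\varphi_0$ be a median of $\varphi$ on $V$.

If $u\in V$ is unmarked, then $\varphi(u)=\sum_{u'}H(u,u')\varphi(u'^{\,-})$. If the fixed path ending at $u'$ has no mark, then $\varphi(u'^{\,-})=\varphi(u')$. At most $d$ vertices violate the first hypothesis, and at most $d$ paths violate the second. So $\sum_{u\in V}|\varphi(u)-(H\varphi)(u)|\le2d$. Since $H$ is doubly stochastic,
$$\sum_{u,u'}H(u,u')(\varphi(u)-\varphi(u'))^2=2\sum_{u\in V}\varphi(u)\bigl(\varphi(u)-(H\varphi)(u)\bigr)\le4d .$$
By Cauchy–Schwarz,
$$\sum_{u,u'}H(u,u')\,|\varphi(u)-\varphi(u')|\le2\sqrt{dn}\le2nr^{-19/2}.\tag{5.3}$$

**Case 1:** *At least $\delta^2n$ vertices of $V$ have $\varphi\ge\varphi_0+\delta^2$, or at least $\delta^2n$ have $\varphi\le\varphi_0-\delta^2$.*

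The two possibilities are symmetric, so assume the first. For $\varphi_0\le x<\varphi_0+\delta^2$, the set $U_x=\{u\in V:\varphi(u)>x\}$ and its complement in $V$ both have size at least $\delta^2n$. The integral of $\partial U_x$ over this interval is at most the left side of (5.3). So some $x$ has $\partial U_x\le nr^{-8}$. Proposition 4.3 gives $\mathbb E\,X\ge2-2\delta-o(1)$, and the conclusion follows from $F\le1$.

**Case 2:** *Neither holds.*

There are at most $\delta^3n$ vertices outside $V$, so
$$\sum_{v\in[n]}|\varphi(v)-\varphi_0|\le4\delta^2n.\tag{5.4}$$
The variable $F$ is determined by the choices of the probe and by the first $2K$ steps of the walks from $i$ and from the decoys. By Corollary 3.4, we may replace these walks by independent walks of the model, changing $\mathbb E\,F$ by $o(1)$. We work in the model until the last paragraph of the proof. Put $p=\mathbb P(z=1\mid\Gamma)$.

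For every vertex $u$,
$$\sum_{i\in D}\sum_{k\ge0}\mathbb P_i(u_k=u,\ \lambda>k)\le1,\tag{5.5}$$
since the left side is the probability that the chain $G^{\mathsf T}$ started at $u$ ever visits $D$. This has two consequences.

First, $u_\lambda$ equals any given mark with probability at most $1/d$. All states of a finite doubly stochastic chain are recurrent, so $\lambda$ is finite and $u_\lambda$ is uniform on $D$. Hence $\mathbb E\,p=\bar y$.

Second, the probability that the probe does not fail and $u_{j-1}$ equals a given vertex is at most $1/(d\Delta)\le1/(\delta n)$. Since $P$ is doubly stochastic, the same bound holds for $b_j$ and any given arc. In particular, the probe reaches a fixed arc $b_j$ without failing with probability at most $\delta^2$.

Now condition on an initial segment for which the probe does not fail and $b=b_j$ is free. Let $c_k$ be the color of the route of $v_k$, and put $a_k=nQ(b,v_k)\in[0,r]$. Given the list, the routes are independent, and their laws do not depend on which entry is $u_j$. By Bayes' rule,
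$$p=\frac{\sum_ka_kc_k}{\sum_ka_k}.$$
The terms coming from the decoys are independent. For each of them, $a_k$ has mean $1$, and $a_kc_k$ has mean $\varphi_b:=\sum_vQ(b,v)\varphi(v)$. Both have variance at most $r$. The one remaining term is at most $r$. Since $q\ge r^2$, Chebyshev's inequality shows that $|p-\varphi_b|$ has conditional mean $o(1)$.

By (5.4), $\frac1{\delta n}\sum_b|\varphi_b-\varphi_0|\le4\delta$. Altogether,
$$\mathbb E\,|p-\varphi_0|\le\mathbb P(\text{failure})+\delta^2+4\delta+o(1)\le\mathbb P(\text{failure})+5\delta .$$
Since $\mathbb E\,p=\bar y$, we have $\mathbb E|p-\bar y|\le2\,\mathbb E|p-\varphi_0|$. It follows that $\mathbb E\,F\le10\delta$ in the model.

For the tame pair we therefore have $\mathbb E\,F\le10\delta+o(1)$. Proposition 4.3 gives $2(\mathbb E\,X-1)\ge-4\delta^3-o(1)$, and the conclusion follows. ∎

### 5.3. Partitions into rectangles

We now sum over the cells of a partition, and the surplus of short cycles cancels.

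**Theorem 5.3.** Partition $\mathfrak S_n\times\mathfrak S_n$ into at most $n^{\varepsilon n/2}$ rectangles. Let $(\sigma,\tau)$ be uniform, and let $\Pi$ be its cell. Then a probe satisfies
$$\mathbb E\,\bigl|\mathbb P(z=1\mid\Pi,\Gamma)-\bar y\bigr|\le14\delta .$$

*Proof.* For each cell $C$, let $\psi_C(\Gamma)$ be the sign of $\mathbb P(z=1\mid\Pi=C,\Gamma)-\bar y$. Set $\psi_C(\Gamma)=0$ if this is undefined or if $\Gamma$ is not short. Let $F_C$ be the corresponding variable of Proposition 5.2, and put
$$g_C(\sigma,\tau)=\mathbb E[F_C\mid\sigma,\tau]-2\bigl(X(\tau\sigma^{-1})-1\bigr)-11\delta .$$
Then $g_C\le3$, and $g_C$ has negative mean for every tame pair. By Proposition 3.2, $\mathbb E[\mathbf 1_Cg_C]<n^{-\varepsilon n}$ under the uniform law.

Sum over the cells, and use (4.1) and (5.2). We obtain
$$\mathbb E\bigl[\psi_\Pi(\Gamma)(z-\bar y)\bigr]\le2\,\mathbb P(\text{failure})+2(\mathbb E\,X-1)+11\delta+n^{-\varepsilon n/2}\le13\delta+o(1).$$
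The left side differs from the quantity in the theorem by at most $\mathbb P(\Gamma\text{ is not short})=o(1)$. ∎

The record determines $i$, so Theorem 1.5 follows by Jensen's inequality.

## 6. Lower Bounds

We first prove a lower bound for a disjointness problem whose bits are the colors at the ends of paths. The graph problems then follow by short reductions.

### 6.1. Disjointness at the ends of paths

Split each mark into a *source*, which keeps the outgoing arc, and a *sink*, which keeps the incoming arc. We call the result a *pool*. Thus a pool has $N$ arcs, $d$ sources, $d$ sinks and $N-d$ inner vertices. The bijection $\sigma$ sends the arcs to the sources and inner vertices, and the bijection $\tau$ sends the arcs to the sinks and inner vertices.

The excursions become disjoint paths, which define a bijection $\rho$ from sources to sinks. Conversely, identifying the sources with the sinks in any fixed way recovers the setting of Section 5.

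Put $d=\lceil N^{1-20\alpha}\rceil$. In the problem $\mathrm{ENDS}_N$ there are two pools $(\sigma_1,\tau_1)$ and $(\sigma_2,\tau_2)$, which share their sources and are otherwise disjoint. Alice holds $\sigma_1$ and $\tau_2$, and Bob holds $\tau_1$ and $\sigma_2$. Both know colorings $y_1,y_2$ of the two sets of sinks by $0$ and $1$.

For a source $j$, put $z_{a,j}=y_a(\rho_a(j))$. The players are promised that at most one source $j$ has $z_{1,j}=z_{2,j}=1$, and they must decide whether there is one.

**Theorem 6.1.** For large $N$, every protocol for $\mathrm{ENDS}_N$ with error $1/100$ uses more than $\frac\varepsilon{10}N\log_2N$ bits.

*Proof.* Choose the four bijections uniformly and independently. Independently, choose a uniform source $i$, and place each other source in $W_1$ or $W_2$ by a fair coin. Set $z_{a,j}=0$ for $j\in W_a$, and let all remaining bits $z_{a,j}$ be independent and uniform. Define $y_a$ by $y_a(\rho_a(j))=z_{a,j}$. Only $i$ can have both bits equal to $1$, so the promise holds. Abbreviate $z_a=z_{a,i}$.

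Suppose that a deterministic protocol with at most $\frac\varepsilon{10}N\log_2N$ bits has error at most $1/100$ on this distribution. Let $\Pi$ be its transcript.

Let $\xi_a$ record $y_a$ and the paths of pool $a$ that start in $W_a$. Deleting these paths leaves a *residual pool*. Given $i,W_1,W_2,\xi_1,\xi_2$, the four bijections of the residual pools are uniform and independent. Probe each residual pool at the source $i$, with independent depths and decoys, and let $\Gamma_1,\Gamma_2$ be the records. Put
$$\Omega=(i,W_1,W_2,\xi_1,\xi_2,\Gamma_1,\Gamma_2).$$

By Observation 5.1, the players' inputs are independent given $\Omega$. Moreover, given $\Omega$, the bit $z_1$ is a function of Bob's input $\tau_1$, and $z_2$ is a function of Alice's input $\tau_2$. Hence $z_1$ and $z_2$ are independent given $(\Omega,\Pi)$. Put $p_a=\mathbb P(z_a=1\mid\Omega,\Pi)$.

**Claim.** *We have $\mathbb E\bigl[(1-p_2)\,|p_1-\tfrac12|\bigr]\le\frac1{100}$, and the same holds with the indices exchanged.*

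Write $\mathbb P'$ and $\mathbb E'$ for conditioning on $z_2=0$, an event of probability $\frac12$. The expectation in the claim equals $\frac12\mathbb E'|p_1-\frac12|$. By conditional independence, $p_1=\mathbb P'(z_1=1\mid\Omega,\Pi)$.

Let $\Theta=(W_1,\xi_1,\sigma_2,\tau_2,y_2)$. Under $\mathbb P'$, the bits $z_{2,j}$ are uniform for $j\in W_1$ and zero for all other $j$. So, given $W_1$, the law of the whole input does not depend on $i$. Consequently, given $\Theta$:

- the first residual pool is uniform;
- $i$ is an independent uniform source of that pool;
- $\Pi$ partitions the pairs of bijections of that pool into at most $N^{\varepsilon N/10}$ rectangles.

We check the sizes required by Theorem 5.3. By (5.1), with probability $1-o(1)$ all paths in the first pool have length at most $N^{22\alpha}$. Each path other than that of $i$ is deleted independently with probability $\frac12$. By Chebyshev's inequality, with probability $1-o(1)$ the residual pool has $n\ge N/3$ arcs and $d'\ge d/3$ sources. In that case
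$$n^{19\alpha}\le n/d'\le n^{21\alpha}\qquad\text{and}\qquad N^{\varepsilon N/10}\le n^{\varepsilon n/2}.$$
The colors of the residual sinks are independent and uniform, so their mean tends to $\frac12$ in probability. Theorem 5.3 now gives
$$\mathbb E'\,\bigl|\mathbb P'(z_1=1\mid\Theta,\Gamma_1,\Pi)-\tfrac12\bigr|\le14\delta+o(1)\le\tfrac1{50}.$$

The record $\Gamma_1$ contains $i$. The variables $W_2,\xi_2,\Gamma_2$ are functions of $\Theta$, $i$ and the independent choices of the second probe. Adding them to the conditioning therefore leaves the inner probability unchanged. Jensen's inequality then lets us condition on $(\Omega,\Pi)$ alone, which gives $\mathbb E'|p_1-\frac12|\le\frac1{50}$. The other half of the claim follows by exchanging the pools and the players.

To finish, note that all $p_1,p_2\in[0,1]$ satisfy
$$(1-p_1)(1-p_2)\le9p_1p_2+4(1-p_2)\,|p_1-\tfrac12|+4(1-p_1)\,|p_2-\tfrac12|.$$
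The first term on the right suffices when $p_1,p_2\ge\frac14$, and one of the other two suffices otherwise.

Multiply this inequality by the indicator that the protocol answers "no", and take expectations. The left side becomes the probability that the protocol answers "no" and $z_1=z_2=0$. This is at least $\frac14-\frac1{100}$. The first term on the right is at most nine times the error. By the claim we get $0.24\le0.09+0.08$, a contradiction. ∎

### 6.2. Graph problems

*Proof of Theorem 1.2.* Given an instance of $\mathrm{ENDS}_N$, form a graph whose vertices are the arcs, inner vertices, sources and sinks of both pools, together with $s$ and $t$. Join each arc $b$ of pool $a$ to $\sigma_a(b)$ and to $\tau_a(b)$. Join $s$ to the sinks with $y_1=1$, and join $t$ to the sinks with $y_2=1$. There are at most $5N$ vertices, and every edge is known to one of the players.

After deleting $s$ and $t$, the graph consists of cycles and of one path through each source $j$, running from $\rho_1(j)$ to $\rho_2(j)$. So $s$ is joined to $t$ exactly when $z_{1,j}=z_{2,j}=1$ for some $j$. Take $N=\lfloor n/5\rfloor$, pad with isolated vertices, and apply Theorem 6.1. For the upper bound, Alice sends a spanning forest. ∎

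*Proof of Corollary 1.3.* (1) Given a graph on a vertex set $W$, take a left copy of $W\setminus\{t\}$ and a right copy of $W\setminus\{s\}$. Join the two copies of each vertex other than $s$ and $t$. Also join the left copy of $u$ to the right copy of $v$ whenever $u$ and $v$ are adjacent. An $s$–$t$ path gives a perfect matching. Conversely, following a perfect matching from $s$ traces a path to $t$. Now apply Theorem 1.2.

(2) Use the graph built in the proof of Theorem 1.2, keeping parallel edges distinct. Split each edge into two half-edges, and attach one spare half-edge at each of $s$ and $t$. No vertex meets two private edges of the same player. So the half-edges have public names, as does a cyclic order of them around each vertex.

Let $\kappa$ be the permutation given by these cyclic orders. Let $\iota_A$, $\iota_B$ and $\iota_0$ exchange the two halves of each of Alice's edges, Bob's edges and the public edges, respectively. Put $\sigma=\iota_A$ and $\tau=\kappa\iota_0\iota_B$.

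Each cycle of $\tau\sigma^{-1}$ stays in one component of the graph. On a component that is a tree, $\tau\sigma^{-1}$ is a single cycle, namely the tour around the tree. By the promise, the components of $s$ and $t$ are trees. So the two spare half-edges lie in the same cycle exactly when $s$ is joined to $t$. There are at most $9N$ half-edges. Name the spare ones $1$ and $2$, pad with fixed points, and apply Theorem 6.1. For the upper bound, Alice sends $\sigma$.

(3) A cut query returns the number of edges leaving a chosen vertex set. Given an instance of $\mathrm{STCONN}_n$, place Alice's edges and Bob's edges on two separate copies of the vertex set, and join the two copies of each vertex. The resulting graph is simple, and $s$–$t$ connectivity is preserved. The players can answer a cut query by exchanging $O(\log n)$ bits, so Theorem 1.2 forces $\Omega(n)$ queries. Apers et al. [AEG] give a zero-error algorithm that finds a spanning forest of a simple graph with $O(n)$ cut queries in expectation. Truncating it gives the upper bound. ∎

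## 7. Concluding Remarks

### 7.1. Quantum protocols

Our proof uses the partition of the inputs into rectangles twice: to cancel the surplus of short cycles, and to make $z_1$ and $z_2$ conditionally independent. Quantum protocols provide no such partition.

**Problem 7.1.** Does $s$–$t$ connectivity require $\Omega(n\log n)$ qubits of communication?

### 7.2. Matchings

Our hard instances have $O(n)$ edges, so they can be solved with $O(n\log n)$ bits. Any further improvement for matchings needs denser graphs.

**Problem 7.2.** Determine the randomized communication complexity of bipartite perfect matching, which now lies between $\Omega(n\log n)$ and $O(n\log^2n)$.
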